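\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,booktabs}
\usepackage[a4paper,margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\comb}{\operatorname{comb}}
\newcommand{\bn}{\mathbf{n}}

\begin{document}
\title{A tree model for mirror maps, and Dwork supercongruences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the question of what the coefficients of mirror maps count. We show that the naive mirror map of every Batyrev--Borisov family, and in particular the mirror map of the quintic, is a generating function of forests. The trees in these forests are balanced and have no balanced proper subtree. As a result the mirror map is an Euler product with non-negative integer exponents. The proof uses cutting and cycling, as Zonneveld did to count rigid quadrangulations.

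Giving the base of our objects a negative length produces truncated periods. We use this to prove that, for the excellent Frobenius lift, Dwork's congruences hold modulo $p^{2s}$ instead of $p^s$. This covers the simplicial, hypercubic, hyperoctahedral and $A_d$ families in every dimension. A strengthening of this kind was conjectured by Beukers and Vlasenko.
\end{abstract}

\section{Introduction}

The mirror map of the quintic threefold appeared in the work of Candelas, de la Ossa, Green and Parkes \cite{COGP}. It is $q=t\,\psi(t)^5$, with
\[
\psi(t)=1+154\,t+155423\,t^2+237738254\,t^3+\cdots .
\]
It is defined as the exponential of a quotient of two series, and the definition gives no hint that its coefficients are positive integers. Integrality for toric families was conjectured by Batyrev and van Straten \cite{BvS}. It was proved in many cases by $p$-adic methods \cite{LY98,Zud,KR10,Del}, and for Greene--Plesser mirrors through homological mirror symmetry \cite{GHHPS}. Krattenthaler and Rivoal \cite{KR12} proved positivity for one-parameter families. Bleau and Sheridan \cite{BS} conjectured both properties for a large class of series in several variables, and asked whether they have a geometric or enumerative explanation. To our knowledge no combinatorial model for these coefficients has been given, even for the quintic.

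A second question concerns the periods themselves. Let $g$ be a Laurent polynomial with integer coefficients whose Newton polytope has the origin as its only interior lattice point. Let $P(\tau)$ be the generating function of the constant terms of the powers of $g$, and let $P_m$ be the sum of its terms of degree less than $m$. For an odd prime $p$, a Frobenius lift $\sigma$ and all $m,s\geq1$,
\begin{equation}\label{eq:dwork}
\frac{P(\tau)}{P(\tau^\sigma)}\equiv\frac{P_{mp^s}(\tau)}{P_{mp^{s-1}}(\tau^\sigma)}\pmod{p^s}.
\end{equation}
These congruences go back to Dwork \cite{Dw}, and in this generality they are due to Mellit, Beukers and Vlasenko \cite{MV,BV12}. For certain very symmetric $g$, Beukers and Vlasenko \cite{BV3} constructed an \emph{excellent} lift, for which the expansion coefficients of $1/(1-\tau g)$ satisfy congruences modulo $p^{2s}$. A version of \eqref{eq:dwork} modulo $p^{2s}$ was one of the motivations of their paper, and they left it as a conjecture. Related congruences modulo $p^2$ for modular families were obtained in \cite{Beu}.

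The idea of a tree model comes from planar maps. Zonneveld \cite{Zon} recently counted Budd's rigid quadrangulations \cite{Budd} with labelled trees, which explained formulas of Bousquet-M\'elou and Elvey Price \cite{BMEP}. A tree bijection for quartic Eulerian orientations has since been found \cite{ADS}. Zonneveld gives his trees a base-length, which may be any integer, and relaxes the constraints until binomial coefficients count them. He then cuts away the parts with base-length zero. Finally he cycles subtrees, which accounts for an exponential in the generating function.

In this paper we carry out similar steps for words whose base is a lattice vector. Cutting explains the quotient in the definition of the mirror map, and cycling explains the exponential. Negative base-lengths lead to the truncations in \eqref{eq:dwork}.

\subsection{Mirror maps}

We use the setting of \cite{BS}. \emph{Step data} consists of a finite ordered alphabet $I$, a partition of $I$ into \emph{colours} $I_1,\dots,I_c$, and a vector $v_a\in\Z^d$ for each letter $a$. We let $\N=\{0,1,\dots\}$, and $e_a$ is the unit vector of $\R^I$ at $a$. For $k\in\R^I$ we write
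\[
Vk=\sum_{a\in I}k_av_a,\qquad |k|_i=\sum_{a\in I_i}k_a,
\]
and for $k\in\N^I$ we put $\comb(k)=\prod_i|k|_i!\big/\prod_ak_a!$. Let $H_n=1+\frac12+\dots+\frac1n$. For a letter $a\in I_i$, define power series in the variables $z=(z_a)_{a\in I}$ by
\[
\phi_0=\sum_{Vk=0}\comb(k)z^k,\qquad
\phi_a=\sum_{Vk=0}\comb(k)\big(H_{|k|_i}-H_{k_a}\big)z^k,\qquad
\psi_a=\exp(\phi_a/\phi_0),
\]
where $k$ runs over $\N^I$. The series $q_a=z_a\psi_a$ form the \emph{naive mirror map}.

The mirror map used in mirror symmetry has an additional term, which comes from integer relations $Vk=0$ with exactly one negative entry. We call the data \emph{pure} if there is no such relation. The two maps then coincide. The quintic is given by pure data with one colour and five letters, whose vectors are a basis of $\Z^4$ and minus its sum. In that case $\psi_a=\psi(z_1z_2z_3z_4z_5)$ for every $a$.

Let $\Delta_i$ be the convex hull of $0$ and the vectors of colour $i$, and let $\Delta=\Delta_1+\dots+\Delta_c$. The data is \emph{Fano} if $0$ is the unique interior lattice point of $\Delta$. In the construction of Batyrev and Borisov \cite{BB} the polytope $\Delta$ is reflexive, so each facet lies in a hyperplane $\ell=1$ with $\ell$ an integral linear form. We need only the following property.

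\begin{definition}
A \emph{guide} assigns a colour $\iota(y)$ to each non-zero $y\in\Z^d$, such that $|k|_{\iota(y)}\geq1$ for all $k\in\R_{\geq0}^I$ with $Vk=y$. Step data that has a guide is called \emph{guided}.
\end{definition}

All Batyrev--Borisov data is guided. So is all Fano data with one colour or with one parameter (Lemma~\ref{lem:guided}).

\subsection{M-trees}

All letters of a \emph{word} are required to have the same colour. The \emph{content} $k(u)\in\N^I$ of a word $u$ records how often each letter occurs, and $|u|$ is its length. A \emph{Lyndon word} is a non-empty word that is lexicographically strictly smaller than each of its non-trivial rotations.

A sequence $(u_0,\dots,u_n)$ of Lyndon words defines plane trees $T_0,\dots,T_n$ with letters on the edges. We start from a single vertex $T_{-1}$. The tree $T_j$ has a new root, which is joined to $|u_j|$ copies of $T_{j-1}$ by edges that spell $u_j$. The content of a tree counts the letters on its edges, so
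\[
k(T_j)=|u_j|\,k(T_{j-1})+k(u_j).
\]
We call $\eta_j=-Vk(T_j)$ the \emph{deficit} of $T_j$. A tree with deficit $0$ is \emph{balanced}.

\begin{definition}
Fix a guide $\iota$ and a letter $a\in I_i$. The tree $T_n$ is an \emph{M-tree of type $a$} if
\begin{enumerate}[label=(M.\arabic*),nosep]
\item $u_0$ is a word in the alphabet $I_i\setminus\{a\}$;
\item $T_n$ is balanced, and none of $T_0,\dots,T_{n-1}$ is balanced;
\item $u_j$ has colour $\iota(\eta_{j-1})$ for $1\leq j\leq n$.
\end{enumerate}
The set of these trees is denoted by $\mathcal M_a$.
\end{definition}

With one colour, (M.3) holds automatically. For the quintic, a tree is balanced when the five letters occur equally often. Our first result is the following.

\begin{theorem}\label{thm:trees}
For guided step data and every letter $a$,
\begin{equation}\label{eq:euler}
\psi_a=\prod_{T\in\mathcal M_a}\frac{1}{1-z^{k(T)}}.
\end{equation}
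Hence the coefficient of $z^k$ in $\psi_a$ is the number of multisets of M-trees of type $a$ with total content $k$.
\end{theorem}

In particular $\psi_a$ has integer coefficients and $\log\psi_a$ has non-negative coefficients, as \cite[Conjecture~A]{BS} predicts. These two properties do not imply that the exponents of the Euler product are non-negative. For instance, $(1+z)/(1-z)$ has both properties and has a negative exponent.

\subsection{Truncated periods}

Fix $r\geq1$ and positive integers $\delta_1,\dots,\delta_c$ with sum $\delta\geq2$. Writing $n=n_1+\dots+n_r$, we set
\begin{align*}
A(t)&=\sum_{n_1,\dots,n_r\geq0}\frac{(\delta_1n)!\cdots(\delta_cn)!}{(n_1!\cdots n_r!)^{\delta}}\,t^n,\\
B(t)&=\sum_{n_1,\dots,n_r\geq0}\frac{(\delta_1n)!\cdots(\delta_cn)!}{(n_1!\cdots n_r!)^{\delta}}\Big(\sum_{i=1}^c\delta_iH_{\delta_in}-\delta H_{n_1}\Big)t^n.
\end{align*}
The canonical coordinate is $q(t)=t\exp(B(t)/A(t))$. We will see that it lies in $t+t^2\Z[[t]]$. Hence for every prime $p$ there is a unique series $t^\sigma\in t\Z[[t]]$ with $q(t^\sigma)=q(t)^p$. Let $A_M$ be the sum of the terms of $A$ of degree less than $M$.

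\begin{theorem}\label{thm:super}
For every odd prime $p$ and all $M,s\geq1$,
\begin{equation}\label{eq:super}
\frac{A(t)}{A(t^\sigma)}\equiv\frac{A_{Mp^s}(t)}{A_{Mp^{s-1}}(t^\sigma)}\pmod{p^{2s}}.
\end{equation}
\end{theorem}

For the four series of Laurent polynomials below we have $P(\tau)=A(\tau^\nu)$.
\begin{center}
\begin{tabular}{llccc}
\toprule
family & $g$ & $r$ & $(\delta_1,\dots,\delta_c)$ & $\nu$\\
\midrule
simplicial & $x_1+\dots+x_d+(x_1\cdots x_d)^{-1}$ & $1$ & $(d+1)$ & $d+1$\\
hypercubic & $\prod_{i=1}^d(x_i+x_i^{-1})$ & $1$ & $(2,\dots,2)$, $c=d$ & $2$\\
hyperoctahedral & $\sum_{i=1}^d(x_i+x_i^{-1})$ & $d$ & $(2)$ & $2$\\
$A_d$ & $(1+\sum_{i=1}^dx_i)(1+\sum_{i=1}^dx_i^{-1})$ & $d+1$ & $(1,1)$ & $1$\\
\bottomrule
\end{tabular}
\end{center}
For these families the excellent lift of \cite{BV3} raises the canonical coordinate to the power $p$, so on $t=\tau^\nu$ it is our $\sigma$. Theorem~\ref{thm:super} therefore says that \eqref{eq:dwork} holds modulo $p^{2s}$ whenever $\nu$ divides $m$. Section~\ref{sec:outlook} shows that the condition on $m$ cannot be dropped and that the exponent cannot be raised in general. The theorem also covers the complete intersections in a projective space ($r=1$) and the sums $\sum_j\binom nj^{\delta}$ ($r=2$ and all $\delta_i=1$).

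\subsection{Sketch of proof and outline}

In section~\ref{sec:sentences} we introduce sentences, which are tuples of words with a prescribed sum, called the base. They are counted by multinomial coefficients.

In section~\ref{sec:chains} we cut a sentence into blocks until a balanced sentence remains. The length of each block is the number of repetitions in the previous one. With this rule, the blocks can be rotated independently of each other without changing where the later cuts fall.

Section~\ref{sec:enum} turns this into generating functions and proves Theorem~\ref{thm:trees}.

In section~\ref{sec:super} we compare the bases $y$ and $py$ by means of a differential operator. Positive base-lengths show that, in the coordinates $q_a$, this operator has no first order part. This doubles the exponent in the congruences. Negative base-lengths then give Theorem~\ref{thm:super}.

Section~\ref{sec:outlook} contains examples and some remaining questions.

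\section{Sentences}\label{sec:sentences}

We first check that guides exist in the cases of interest.

\begin{lemma}\label{lem:guided}
Step data is guided if $\Delta$ is reflexive. It is also guided if it is Fano and either $c=1$ or the kernel of $V$ has dimension one.
\end{lemma}

\begin{proof}
Let $y\in\Z^d$ be non-zero. Suppose that $\Delta$ is reflexive. Since $\Delta$ is bounded, some facet form $\ell$ has $\ell(y)>0$, and so $\ell(y)\geq1$. The maxima of $\ell$ on $\Delta_1,\dots,\Delta_c$ are non-negative integers with sum $1$. Thus one of them, say on $\Delta_i$, is $1$ and the others are $0$. If $k\geq0$ and $Vk=y$, then $1\leq\ell(y)\leq|k|_i$. We take $\iota(y)=i$.

In the other two cases $0$ is interior to $\Delta$. Hence the polyhedron $\{k\geq0:Vk=y\}$ is non-empty, and the kernel of $V$ contains a vector with positive entries. Some point $k$ of the polyhedron minimizes all $|k|_i$ at once. This is clear for $c=1$, and for a one-dimensional kernel the polyhedron is a half-line with a positive direction. If all $|k|_i$ were less than $1$, then $y\in\lambda\Delta$ for some $\lambda<1$, and $y$ would be a second interior lattice point. So some $|k|_i\geq1$, and we take $\iota(y)=i$.
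\end{proof}

A \emph{sentence} is a tuple of $c$ possibly empty words, one of each colour. Its content $k$ is the sum of their contents, and its \emph{base} is $Vk$. It is \emph{balanced} if its base is $0$. There are $\comb(k)$ sentences with content $k$. We define
\[
G_y=\sum_{k\in\N^I,\ Vk=y}\comb(k)z^k,\qquad F_y=\frac{G_y}{G_0}\in\Z[[z]].
\]
Note that $G_0=\phi_0$ and $F_0=1$. When $y=mv_a$, we call $m$ the \emph{base-length}.

\begin{remark}
Sentences play the role of the pre-Q-trees of \cite{Zon}. For the generating function of Q-trees with base-length $-m\leq0$, the formulas proved there give
\[
\frac{d}{dt}Q^{(-m)}(t)=\frac{\sum_n\binom{2n}{n}\binom{2n+m}{n}R(t)^n}{\sum_n\binom{2n}{n}^2R(t)^n}.
\]
This is $F_{mv_a}/z_a^m$ for the step data of two quadrics in $\mathbb P^3$, with the product of the four variables set to $R(t)$.
\end{remark}

\section{Chains}\label{sec:chains}

From now on the data is guided and a guide $\iota$ is fixed. A non-empty word is \emph{primitive} if it is not a proper power. We use two standard facts \cite{Lot}. Every non-empty word is a power of a unique primitive word. A primitive word $u$ has $|u|$ distinct rotations, all primitive, and exactly one of them is a Lyndon word.

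\begin{definition}
A \emph{pre-chain} with base $\eta\in\Z^d$ is a possibly empty sequence $C=(u_1,\dots,u_n)$ of primitive words such that the vectors
\[
\eta_0=\eta,\qquad \eta_j=|u_j|\,\eta_{j-1}-Vk(u_j)
\]
satisfy
\begin{enumerate}[label=(C.\arabic*),nosep]
\item $\eta_n=0$, and $\eta_j\neq0$ for $j<n$;
\item $u_j$ has colour $\iota(\eta_{j-1})$ for $1\leq j\leq n$.
\end{enumerate}
Its \emph{degree} and \emph{content} are
\[
\deg C=|u_1|\cdots|u_n|,\qquad k(C)=\sum_{j=1}^n|u_{j+1}|\cdots|u_n|\,k(u_j).
\]
A \emph{chain} is a pre-chain that consists of Lyndon words. The set of chains with base $\eta$ is denoted by $\mathcal C_\eta$.
\end{definition}

The only pre-chain with base $0$ is the empty one, which has degree $1$. There are finitely many pre-chains with a given content.

\begin{lemma}[Cutting]\label{lem:cut}
Let $\eta\in\Z^d$ and $m\geq1$. Sentences $w$ with base $m\eta$ are in bijection with pairs $(C,w')$, where $C$ is a pre-chain with base $\eta$ whose degree divides $m$, and $w'$ is a balanced sentence. Under this bijection
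\[
k(w)=\frac{m}{\deg C}\,k(C)+k(w').
\]
\end{lemma}

\begin{proof}
Put $w_0=w$, $m_0=m$ and $\eta_0=\eta$. Suppose that we have a sentence $w_{j-1}$ with base $m_{j-1}\eta_{j-1}$. If $\eta_{j-1}=0$, we stop and let $w'=w_{j-1}$.

Otherwise, the real vector $k(w_{j-1})/m_{j-1}$ is non-negative and has image $\eta_{j-1}$ under $V$. By the definition of a guide, the word of colour $\iota(\eta_{j-1})$ in $w_{j-1}$ has at least $m_{j-1}$ letters. We cut off its first $m_{j-1}$ letters. They form a power $u_j^{m_j}$ of a unique primitive word $u_j$, where $m_{j-1}=m_j|u_j|$. The remaining sentence $w_j$ has base
\[
m_{j-1}\eta_{j-1}-m_jVk(u_j)=m_j\eta_j ,
\]
so the step can be repeated.

Each step removes at least one letter, so the procedure stops, say after $n$ steps. Then $C=(u_1,\dots,u_n)$ is a pre-chain and $m=m_n\deg C$. The removed content is $\sum_jm_jk(u_j)=m_nk(C)$.

Conversely, given $(C,w')$, the numbers $m_j=m/(|u_1|\cdots|u_j|)$ are integers. Starting from $w'$, we place $u_n^{m_n},\dots,u_1^{m_1}$, in this order, in front of the words of their colours. Once $u_j^{m_j}$ has been placed, the base is $m_{j-1}\eta_{j-1}$. By (C.1) and (C.2), the procedure above removes exactly these blocks and then stops. The two constructions are therefore inverse to each other.
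\end{proof}

\begin{lemma}[Cycling]\label{lem:cycle}
Replace every word of a pre-chain by its Lyndon rotation. This maps the pre-chains with base $\eta$ onto $\mathcal C_\eta$ and preserves degree and content. A chain $C$ has exactly $\deg C$ preimages.
\end{lemma}

\begin{proof}
The vectors $\eta_j$, the conditions (C.1) and (C.2), the degree and the content depend only on the contents of the words. So each $u_j$ may be rotated independently of the others, and it has $|u_j|$ distinct rotations.
\end{proof}

\section{Enumeration}\label{sec:enum}

\begin{proposition}\label{prop:chains}
For $\eta\in\Z^d$ and $m\geq1$,
\begin{equation}\label{eq:F}
F_{m\eta}=\sum_{\substack{C\in\mathcal C_\eta\\ \deg C\,\mid\, m}}\deg C\cdot z^{\,mk(C)/\deg C}.
\end{equation}
Consequently, for a formal variable $X$,
\begin{equation}\label{eq:exp}
\exp\Big(\sum_{m\geq1}\frac{X^m}{m}F_{m\eta}\Big)=\prod_{C\in\mathcal C_\eta}\frac1{1-X^{\deg C}z^{k(C)}}.
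\end{equation}
\end{proposition}

\begin{proof}
Lemma~\ref{lem:cut} writes $G_{m\eta}$ as $G_0$ times a sum over pre-chains, and Lemma~\ref{lem:cycle} turns this sum into \eqref{eq:F}. Putting $m=h\deg C$, we find
\[
\sum_{m\geq1}\frac{X^m}{m}F_{m\eta}=\sum_{C\in\mathcal C_\eta}\sum_{h\geq1}\frac1h\big(X^{\deg C}z^{k(C)}\big)^h,
\]
which is the logarithm of \eqref{eq:exp}.
\end{proof}

This gives a bijective proof of congruences of the type found $p$-adically by Katz \cite{Katz} and by Beukers and Vlasenko \cite{BV12}.

\begin{corollary}\label{cor:gauss}
For every prime $p$ and $y\in p^{s-1}\Z^d$ we have $F_{py}(z)\equiv F_y(z^p)\pmod{p^s}$.
\end{corollary}

\begin{proof}
Write $y=p^{s-1}\eta$ and take $m=p^s$ in \eqref{eq:F}. The chains whose degree divides $p^{s-1}$ contribute $F_y(z^p)$. All other chains in the sum have degree $p^s$.
\end{proof}

It remains to express the harmonic numbers in $\phi_a$ in terms of sentences.

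\begin{lemma}\label{lem:harm}
For $a\in I_i$ we have
\[
\phi_a=\sum_{w}\frac{z^{k(w)}}{|w|}\,G_{-Vk(w)},
\]
where $w$ runs over the non-empty words in the alphabet $I_i\setminus\{a\}$.
\end{lemma}

\begin{proof}
Place $w$ in front of the $i$-th word of a sentence with base $-Vk(w)$. This shows that the right-hand side counts balanced sentences together with a non-empty prefix of the $i$-th word that avoids $a$. A prefix of length $h$ has weight $1/h$.

Fix a content $k$ with $Vk=0$, and let $n=|k|_i$. Among the $\comb(k)$ sentences with this content, each of the $\binom n{k_a}$ sets of positions for the letter $a$ occurs equally often. The coefficient of $z^k$ on the right is therefore
\[
\comb(k)\binom{n}{k_a}^{-1}\sum_{h=1}^{n}\frac1h\binom{n-h}{k_a}.
\]
The sum over $h$ is the coefficient of $x^{n-k_a}$ in $-(1-x)^{-k_a-1}\log(1-x)$. So it is the derivative at $\epsilon=0$ of
\[
[x^{n-k_a}](1-x)^{-k_a-1-\epsilon}=\frac{1}{(n-k_a)!}\prod_{j=k_a+1}^{n}(j+\epsilon).
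\]
This derivative equals $\binom n{k_a}(H_n-H_{k_a})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trees}]
Each word $w$ in Lemma~\ref{lem:harm} is the $m$-th power of one of the $|u_0|$ rotations of a Lyndon word $u_0$. These data are unique, and $|w|=m|u_0|$. Dividing by $\phi_0$ gives
\[
\frac{\phi_a}{\phi_0}=\sum_{u_0}\sum_{m\geq1}\frac{z^{mk(u_0)}}{m}\,F_{-mVk(u_0)},
\]
where $u_0$ runs over the Lyndon words in $I_i\setminus\{a\}$. We apply \eqref{eq:exp} with $X=z^{k(u_0)}$ and $\eta=-Vk(u_0)$, and get
\[
\psi_a=\prod_{u_0}\ \prod_{C\in\mathcal C_{-Vk(u_0)}}\frac{1}{1-z^{\deg C\cdot k(u_0)+k(C)}}.
\]
Write $C=(u_1,\dots,u_n)$, and build the trees $T_j$ from $(u_0,u_1,\dots,u_n)$. Their deficits have the same initial value and the same recursion as the vectors $\eta_j$ of $C$. Hence (C.1) and (C.2) are (M.2) and (M.3), and the pairs $(u_0,C)$ are exactly the M-trees of type $a$. Finally, $k(T_n)=\deg C\cdot k(u_0)+k(C)$.
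\end{proof}

\section{Supercongruences}\label{sec:super}

Fix an odd prime $p$ and let $S=\Z_p[[z]]$. By Theorem~\ref{thm:trees}, each $\psi_a$ has integer coefficients and constant term $1$. So the $q_a$ are a second set of coordinates, and $S=\Z_p[[q]]$. Let $\sigma$ be the continuous $\Z_p$-algebra endomorphism of $S$ with $\sigma(q_a)=q_a^p$, and let $\theta_a=q_a\,\partial/\partial q_a$. We have
\begin{equation}\label{eq:comm}
\theta_a\sigma=p\,\sigma\theta_a,\qquad \sigma(z_a)=z_a^pU_a\quad\text{with }U_a\in1+pS.
\end{equation}
For the second identity, write $z_a=q_a\chi_a(q)$ with $\chi_a$ a unit. Then $U_a=\chi_a(q^p)/\chi_a(q)^p$.

\begin{definition}
Step data is \emph{saturated} if for every $k\in\R^I_{\geq0}$ with $Vk\in\Z^d$ there is an $l\in\N^I$ such that $Vl=Vk$ and $|l|_i\leq|k|_i$ for all $i$.
\end{definition}

\subsection{Bases divisible by $p$}

When $z_a\mapsto z_a^p$ is replaced by $\sigma$, the exponent in Corollary~\ref{cor:gauss} doubles.

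\begin{proposition}\label{prop:super}
Suppose that the data is guided, pure and saturated. Then
\[
F_{py}\equiv\sigma(F_y)\pmod{p^{2s}}\qquad\text{for all }s\geq1\text{ and }y\in p^{s-1}\Z^d.
\]
\end{proposition}

For completely symmetric hypersurfaces in one parameter, congruences of this form are proved in \cite{BV3} by means of higher Hasse--Witt matrices. We need several colours and several parameters, and we argue differently. We start with positive base-lengths, where the argument is the Frobenius method with an integer exponent.

\begin{lemma}\label{lem:positive}
Suppose that the data is pure. For $m\in\N$ we have $F_{mv_a}=q_a^mJ_{a,m}$ with $J_{a,m}\in S$. Each coefficient of $J_{a,m}-1$ is given by a polynomial in $m^2\,\mathbb Q[m]$.
\end{lemma}

\begin{proof}
Let $a\in I_i$. A sentence with base $mv_a$ has content $k+me_a$, where $Vk=0$ and only the entry $k_a$ can be negative. Purity gives $k\geq0$. Hence
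\[
G_{mv_a}=z_a^m\sum_{k\in\N^I,\ Vk=0}\comb(k)z^k\prod_{h=k_a+1}^{|k|_i}\Big(1+\frac mh\Big)=z_a^m\big(\phi_0+m\phi_a+O(m^2)\big),
\]
where every coefficient of the sum is a polynomial in $m$. The same is true of $\psi_a^m=1+m\phi_a/\phi_0+O(m^2)$. Dividing $G_{mv_a}$ by $\phi_0z_a^m\psi_a^m$ proves the lemma.
\end{proof}

Let $\Lambda\supset S$ be the ring of formal sums $\sum_{D\geq0}h_D$, where $h_D$ is a Laurent polynomial in $z$ over $\Z_p$ that is homogeneous of total degree $D$. For $\alpha\in\N^I$ we write $\theta^\alpha=\prod_a\theta_a^{\alpha_a}$ and $|\alpha|=\sum_a\alpha_a$. The next lemma is a form of Dwork's Frobenius structure. Its proof starts from the expansion that is used in \cite{BV12,BV3} to compute the Cartier operator.

\begin{lemma}\label{lem:operator}
Suppose that the data is saturated, and let $N\geq1$. There are $\mu_\alpha\in\Lambda$, all but finitely many zero, such that $\mu_\alpha\in p^2\Lambda$ for $|\alpha|\geq2$ and
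\begin{equation}\label{eq:operator}
F_{py}\equiv\sum_{\alpha}\mu_\alpha\,\sigma(\theta^\alpha F_y)\pmod{p^N}\qquad\text{for all }y\in\Z^d.
\end{equation}
\end{lemma}

\begin{proof}
We work in $\Z_p[x_1^{\pm1},\dots,x_d^{\pm1}][[z]]$. Put $X_a=z_ax^{v_a}$ and
\[
f_i=1-\sum_{a\in I_i}X_a,\qquad \tilde f_i=1-\sum_{a\in I_i}U_aX_a^p .
\]
Then $\prod_if_i^{-1}=\sum_yG_yx^y$. The series $\tilde f_i$ arises from $f_i$ by applying $\sigma$ and replacing $x$ by $x^p$. By \eqref{eq:comm} we have $f_i^p=\tilde f_i-pg_i$, where $g_i$ is a polynomial over $S$ in the $X_a$ of colour $i$. It has degree at most $p$ and no constant term. Expanding $f_i^{-1}=f_i^{p-1}/(\tilde f_i-pg_i)$ gives
\begin{equation}\label{eq:expand}
\prod_if_i^{-1}=\sum_{\bn\in\N^c}p^{|\bn|}\sum_{j}c_{\bn,j}\,X^j\prod_i\tilde f_i^{\,-n_i-1},
\end{equation}
where $|\bn|=\sum_in_i$ and $c_{\bn,j}\in S$. Here $j\in\N^I$ runs over the vectors with $|j|_i<p(n_i+1)$ for all $i$.

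We take the coefficient of $x^{py}$ in \eqref{eq:expand}. Only those $j$ with $Vj\in p\Z^d$ contribute. For each of them we apply saturation to $j/p$ and choose $l\in\N^I$ with $Vl=Vj/p$ and $|l|_i\leq|j|_i/p$. It follows that $|l|_i\leq n_i$ and $z^{j-pl}\in\Lambda$. Moreover,
\[
[x^{py}]\,X^j\prod_i\tilde f_i^{\,-n_i-1}=z^j\,\sigma\Big([x^y]\,x^{Vl}\prod_if_i^{-n_i-1}\Big).
\]
Write $\bn!=\prod_in_i!$. The multinomial theorem gives
\[
[x^y]\,x^{Vl}\prod_if_i^{-n_i-1}=\frac{z^{-l}}{\bn!}\sum_{Vk=y}\Pi(k)\comb(k)z^k=\frac{z^{-l}}{\bn!}\,\Pi(\vartheta)G_y ,
\]
where $\vartheta_a=z_a\,\partial/\partial z_a$, and
\[
\Pi(k)=\prod_a\prod_{h=0}^{l_a-1}(k_a-h)\cdot\prod_i\prod_{h=1}^{n_i-|l|_i}\big(|k|_i+h\big)
\]
is an integer polynomial of degree $|\bn|$ that does not depend on $y$. Altogether,
\begin{equation}\label{eq:Gpy}
G_{py}=\sum_{\bn}\frac{p^{|\bn|}}{\bn!}\sum_{j:\,Vj\in p\Z^d}c_{\bn,j}\,z^{j-pl}\,U^{-l}\,\sigma\big(\Pi(\vartheta)G_y\big).
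\end{equation}

We have $\vartheta_a=\sum_{b}(\vartheta_a\log q_b)\,\theta_b$, and the coefficients $\vartheta_a\log q_b$ lie in $S$. Since $G_y=G_0F_y$, Leibniz' rule writes $\Pi(\vartheta)G_y$ as a combination of the $\theta^\alpha F_y$ with $|\alpha|\leq|\bn|$. The coefficients of this combination lie in $S$ and do not depend on $y$.

Since $p$ is odd, the $p$-adic valuation of $\bn!$ is at most $(|\bn|-1)/2$ for $\bn\neq0$. So the valuation of $p^{|\bn|}/\bn!$ is then at least $(|\bn|+1)/2$. It tends to infinity with $|\bn|$, and being an integer it is at least $2$ when $|\bn|\geq2$. We drop from \eqref{eq:Gpy} the terms for which this valuation is at least $N$, and divide by the unit $G_0$. This gives \eqref{eq:operator}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:super}]
Consider the statement
\[
\theta_a\theta_bF_y\equiv0\pmod{p^{2s-2}}\qquad\text{for all }a,b\in I\text{ and }y\in p^{s-1}\Z^d. \tag{$*_s$}
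\]
It is trivial for $s=1$. We show that $(*_s)$ implies both the proposition for this $s$ and $(*_{s+1})$.

Fix $D\geq0$. By Lemma~\ref{lem:positive} there is a $\kappa\in\N$ such that, for all $a$ and $m$, the coefficients of $J_{a,m}-1$ in degrees at most $D$ lie in $p^{-\kappa}m^2\Z_p$. Choose
\[
m=p^{\kappa+2s},\qquad N=\kappa+4s,
\]
and take $\mu_\alpha$ as in Lemma~\ref{lem:operator}. We write $\approx$ for congruence modulo $p^N$ in all degrees at most $D$. This relation is preserved by multiplication in $\Lambda$, and on $S$ it is preserved by $\sigma$ and the $\theta_a$. Our choices give $m^2\approx0$ and $J_{a,m}\approx J_{a,pm}\approx1$.

Taking $y=0$ in \eqref{eq:operator} gives $\mu_0\approx1$. Next we take $y=mv_a$ and divide by $q_a^{pm}=\sigma(q_a^m)$. This gives
\[
J_{a,pm}\equiv\sum_\alpha\mu_\alpha\,\sigma\Big(\prod_b\big(\theta_b+m\mathbf 1_{b=a}\big)^{\alpha_b}J_{a,m}\Big)\pmod{p^N}.
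\]
Hence $1\approx\mu_0+m\mu_{e_a}$, and so $m\mu_{e_a}\approx0$. It follows that $\mu_{e_a}$ is divisible by $p^{2s}$ in degrees at most $D$.

Now let $y\in p^{s-1}\Z^d$. By $(*_s)$, each term of \eqref{eq:operator} with $|\alpha|\geq2$ is divisible by $p^2\cdot p^{2s-2}$. Therefore $F_{py}\equiv\sigma(F_y)$ modulo $p^{2s}$ in degrees at most $D$. As $D$ was arbitrary, the proposition holds for $s$. Applying $\theta_a\theta_b$ and using \eqref{eq:comm}, we get
\[
\theta_a\theta_bF_{py}\equiv p^2\sigma(\theta_a\theta_bF_y)\equiv0\pmod{p^{2s}},
\]
which is $(*_{s+1})$.
\end{proof}

\subsection{Negative base-lengths}

We now construct step data for the series $A$ of Theorem~\ref{thm:super}. There are $r$ \emph{groups} of $\delta$ letters, and each group has $\delta_i$ letters of colour $i$. We add one letter $\star$, which is alone in a new colour $0$, and we set $\delta_0=1$. The purpose of $\star$ is to record the exponent of $t$.

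For $\xi\in\R^r$ put $|\xi|=\xi_1+\dots+\xi_r$. Let $E(\xi)\in\R^I$ have the entry $\xi_j$ at every letter of group $j$ and the entry $|\xi|$ at $\star$. Then $|E(\xi)|_i=\delta_i|\xi|$ for $0\leq i\leq c$. The quotient $\Z^I/E(\Z^r)$ is torsion-free. We take it as our lattice and let $v_a$ be the class of $e_a$. The kernel of $V$ is then $E(\R^r)$.

\begin{lemma}\label{lem:data}
This step data is pure, guided and saturated.
\end{lemma}

\begin{proof}
We check the three properties in turn.

\emph{Pure.} If some $\xi_j<0$, then $E(\xi)$ has at least $\delta\geq2$ negative entries. Otherwise it has none.

\emph{Guided.} Write a non-zero lattice vector as $y=Vk^0$, with $k^0\in\Z^I$ chosen so that its smallest entry in each group is $0$. Every $k\geq0$ with $Vk=y$ has the form $k^0+E(\xi)$ with $\xi\geq0$. If $k^0$ has a positive entry, we let $\iota(y)$ be the colour of that letter. If not, then $k^0$ vanishes on the groups and $k^0_\star\leq-1$. In that case $k_\star\geq0$ forces $|\xi|\geq1$, so $|k|_1=\delta_1|\xi|\geq1$, and we take $\iota(y)=1$.

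\emph{Saturated.} If $k\geq0$ and $Vk$ is a lattice vector, then $k=k^0+E(\xi)$ with $k^0\in\Z^I$ and $\xi\in[0,1)^r$. For $a\neq\star$ we have $k^0_a=\lfloor k_a\rfloor\geq0$. The integer $h=\max(0,-k^0_\star)$ is at most $|\xi|$. The vector $l=k^0+E(h,0,\dots,0)$ lies in $\N^I$ and has $Vl=Vk$. For every colour,
\[
|l|_i=|k^0|_i+\delta_ih\leq|k^0|_i+\delta_i|\xi|=|k|_i. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:super}]
Let $Z_j$ be $z_\star$ times the product of the $z_a$ in group $j$. Define $Q_j$ in the same way from the $q_a$. The balanced contents are the vectors $E(n)$ with $n\in\N^r$, so
\[
\phi_0=\Phi(Z):=\sum_{n\in\N^r}\frac{(\delta_1|n|)!\cdots(\delta_c|n|)!}{(n_1!\cdots n_r!)^\delta}\,Z^n .
\]
Let $\Phi_M$ be the part of this sum with $|n|<M$.

The sentences with base $-Mv_\star$ have contents $E(n)-Me_\star$, where $n\in\N^r$ and $|n|\geq M$. Since $\star$ is alone in its colour, $\comb(k)$ does not depend on $k_\star$. We obtain
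\begin{equation}\label{eq:tail}
z_\star^M\,F_{-Mv_\star}=1-\frac{\Phi_M(Z)}{\Phi(Z)}.
\end{equation}
For the same reason $\phi_\star=0$, so $q_\star=z_\star$ and $\sigma(z_\star)=z_\star^p$. By Lemma~\ref{lem:data} we may apply Proposition~\ref{prop:super} with $y=-Mp^{s-1}v_\star$. We multiply the result by $z_\star^{Mp^s}$ and use \eqref{eq:tail} on both sides, which gives
\begin{equation}\label{eq:multi}
\frac{\Phi_{Mp^s}}{\Phi}\equiv\sigma\Big(\frac{\Phi_{Mp^{s-1}}}{\Phi}\Big)\pmod{p^{2s}}.
\end{equation}

By Theorem~\ref{thm:trees}, $Q_j/Z_j$ is a series in $Z$ with integer coefficients and constant term $1$. Hence $\Z_p[[Z]]=\Z_p[[Q]]$. Since $\sigma(Q_j)=Q_j^p$, this subring of $S$ is stable under $\sigma$.

Let $\pi:\Z_p[[Z]]\to\Z_p[[t]]$ send every $Z_j$ to $t$. Then $\pi(\Phi)=A$ and $\pi(\Phi_M)=A_M$. By the symmetry between the groups, $\pi$ sends the sum of the $\phi_a$ over any one group to $B$. Thus $\pi(Q_j)=q(t)$ for every $j$, which also shows that $q(t)\in t+t^2\Z[[t]]$. Moreover,
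\[
\pi(\sigma Q_j)=q(t)^p=q(t^\sigma).
\]
The $Q_j$ generate the ring topologically, so $\pi(\sigma h)=(\pi h)(t^\sigma)$ for all $h\in\Z_p[[Z]]$. Applying $\pi$ to \eqref{eq:multi} gives
\[
\frac{A_{Mp^s}(t)}{A(t)}\equiv\frac{A_{Mp^{s-1}}(t^\sigma)}{A(t^\sigma)}\pmod{p^{2s}}.
\]
All four series have constant term $1$, so this is equivalent to \eqref{eq:super}.
\end{proof}

\section{Examples and outlook}\label{sec:outlook}

\subsection{Examples}

For the quintic, an M-tree with five edges uses each letter once. So $u_0$ consists of $h$ of the four letters other than $a$, and the remaining $5-h$ letters form a path. The number of these trees is
\[
\sum_{h=1}^4\binom4h(h-1)!\,(5-h)!=96+36+16+6=154,
\]
which is the coefficient of $t$ in $\psi$. By Theorem~\ref{thm:trees} there are $155423-\binom{155}{2}=143488$ M-trees with ten edges.

Next take one colour and four letters, where $v_1,v_2,v_3$ is a basis of $\Z^3$ and $3v_1+v_2+v_3+v_4=0$. The polytope is reflexive. With $t=z_1^3z_2z_3z_4$, the series
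\[
t\,\psi_1^3\psi_2\psi_3\psi_4=t+744\,t^2+750420\,t^3+\cdots
\]
is the compositional inverse of $1/j(q)$, where $j$ is the modular invariant \cite{LY96}. Its coefficients therefore count sextuples of forests of M-trees.

The condition $\nu\mid m$ that follows Theorem~\ref{thm:super} cannot be dropped. For $g=x+x^{-1}$, $p=3$ and $m=s=1$, the left-hand side of \eqref{eq:dwork} is $1+2\tau^2+6\tau^4+\cdots$, while the right-hand side is $1+2\tau^2$. These differ modulo $9$.

The exponent in \eqref{eq:super} cannot be raised in general. For the hyperoctahedral family with $d=3$,
\[
A(t)=1+6t+90t^2+1860t^3+44730t^4+1172556t^5+\cdots .
\]
For $p=5$ and $M=s=1$, the two sides of \eqref{eq:super} differ at $t^5$ by $1172550=2\cdot3\cdot5^2\cdot7817$.

\subsection{Outlook}

\subsubsection*{Other families}
Theorem~\ref{thm:super} does not cover every completely symmetric family in the sense of \cite{BV3}, nor the prime $2$. Purity is used only in Lemma~\ref{lem:positive}. For impure data one would expect the additional term of the mirror map to enter $\sigma$ at that point. Saturation is what makes the operator in Lemma~\ref{lem:operator} differential, and removing it seems to need a different argument.

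\subsubsection*{Geometry of the trees}
Theorem~\ref{thm:trees} explains the naive mirror map combinatorially. It says nothing about Fano data without a guide, or about the additional term, which can produce negative coefficients \cite{BS}. We also do not know whether M-trees index curves or torus fixed points in a moduli space. Such a description would answer the geometric form of the question of Bleau and Sheridan.

\subsubsection*{A second rotation}
The factor $p^s$ in Corollary~\ref{cor:gauss} is the number of pre-chains above a chain. It would be interesting to find a second family of rotations, on objects counted in the variables $q_a$, that accounts in the same way for the factor $p^{2s}$ in Proposition~\ref{prop:super}.

\end{document}
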